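\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\bH}{\mathbf H}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\modp}{{\rm mod}(p)}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}

\title[Boundary regularity modulo $p$]{Area minimizing hypersurfaces modulo $p$ at the boundary: a geometric thin obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

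\begin{document}

\begin{abstract}
We study area minimizing hypersurfaces $\modp$ in $\R^{m+1}$ near a prescribed $C^2$ boundary $W$ of arbitrary constant multiplicity. For odd $p$ we prove the following alternative outside a closed subset of $W$ of dimension at most $m-2$. Either the current is an integral minimizer with boundary $W$, and hence regular, or its junction is a $C^{1,\alpha}$ submanifold which is tangent to $W$ wherever it touches $W$. The contact set can be any closed set. For even $p$ the same alternative holds at every boundary point with a tangent cone made of half-hyperplanes bounded by $T_qW$, all of multiplicity less than $p/2$. These results follow from a decay theorem whose linearization is the Signorini problem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix integers $m\ge2$, $p\ge3$ and $1\le k\le p/2$, and set $N:=p-k$. This paper describes solutions of the Plateau problem $\modp$ near their prescribed boundary. Our terminology for currents $\modp$ is that of \cite{Fed,DHMS}.

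\begin{definition}\label{d:min}
Let $\Omega\subset\R^{m+1}$ be open and let $W\subset\Omega$ be a relatively closed, oriented $C^2$ submanifold of dimension $m-1$. A \emph{minimizer with boundary $W$} is a locally integer rectifiable $m$-current $T$ in $\Omega$, with multiplicity at most $p/2$, such that
\[
\partial T=-k\cur W\quad\modp
\]
and $\|T\|(U)\le\|T+R\|(U)$ whenever $U\Subset\Omega$ is open and $R$ is an integer rectifiable boundary $\modp$ supported in $U$.
\end{definition}

The sign is a convention: every nonzero constant multiplicity $\modp$ has this form for one of the two orientations of $W$.

\subsection{Structural results}
The interior theory is due to De Lellis, Hirsch, Marchese, Spolaor and Stuvard \cite{DHMSS}; see also Minter and Wickramasekera \cite{MW} and, for $p=3$, Taylor \cite{Tay} and Simon \cite{Sim}. For odd $p$, away from a set of codimension two, the singular set is a $C^{1,\alpha}$ \emph{junction} along which $p$ sheets meet.

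At the boundary, Hardt and Simon \cite{HS} proved complete regularity for integral hypercurrents, and White \cite{W83} extended this to higher multiplicity. For $p=2$ the boundary singular set has dimension at most $m-3$ \cite[Theorem 10.3]{WN}, which is sharp \cite{GP}. We know of no general boundary result for $p\ge3$. The difficulty is that the junction may run along $W$ and may also leave it, so that two kinds of boundary points have to be considered.

\begin{definition}\label{d:points}
A point $q\in W$ is \emph{ordinary} if near $q$ the current $T$ is an area minimizing integral current with $\partial T=-k\cur W$.

It is a \emph{junction point} if there are a neighborhood $U$ of $q$, an exponent $\alpha>0$, and an oriented $C^{1,\alpha}$ submanifold $\Gamma\ni q$ of dimension $m-1$ such that, in $U$:
\begin{itemize}
\item[(i)] $T$ is an area minimizing integral current with $\partial T=p\cur\Gamma-k\cur W$;
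\item[(ii)] every point of $W\setminus\Gamma$ is ordinary, and near every point of $\Gamma\setminus W$ the current is a sum of $p$ minimal hypersurfaces of class $C^{1,\alpha}$ with boundary $\Gamma$;
\item[(iii)] at every point of $\Gamma\cap W$ the two submanifolds are tangent and $T$ has a unique tangent cone.
\end{itemize}
\end{definition}

Ordinary points are regular by \cite{HS,W83}. Our main result is the boundary counterpart of \cite[Theorem 1.3]{DHMSS}.

\begin{theorem}\label{t:odd}
Let $p$ be odd and let $T$ be a minimizer with boundary $W$. There is a relatively closed set $\mathcal S\subset W$ of Hausdorff dimension at most $m-2$, discrete if $m=2$, such that every point of $W\setminus\mathcal S$ is ordinary or a junction point.
\end{theorem}

Junction points can be recognized from a single tangent cone. Write $\R^{m+1}=\R^2\times V$ with $V=\R^{m-1}$ oriented. For a unit vector $\nu\in\R^2$ let $\bH(\nu)=\{(t\nu,y):t>0,\ y\in V\}$, oriented so that $\partial\cur{\bH(\nu)}=\cur V$.

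\begin{definition}\label{d:book}
A \emph{book} is a current $\bC=\sum_{j=1}^N\cur{\bH(\nu_j)}$, where repetitions are allowed. The half-hyperplanes $\bH_j=\bH(\nu_j)$ are its \emph{pages}, and we set $\sigma=\sigma(\bC):=\sum_j\nu_j$. The book is \emph{admissible} if $|\sigma|\le k$ and every page has multiplicity less than $p/2$. An admissible book is \emph{critical} if $|\sigma|=k$. In that case $e:=-\sigma/k$ is a unit vector, and $\bH(e)$ is called the \emph{missing page}.
\end{definition}

\begin{theorem}\label{t:any}
Let $p\ge3$ be arbitrary. Assume that one tangent cone to $T$ at $q\in W$ is an admissible book $\bC_0$, where $V=T_qW$. Then $q$ is a junction point, and the following holds near $q$.
\begin{itemize}
\item[(a)] If $\bC_0$ is not critical, then $\Gamma=W$ and $T=\sum_{j=1}^N\cur{M_j}$. Each $M_j$ is a $C^{1,\alpha}$ minimal hypersurface with boundary $\Gamma$, tangent to $\bH_j$ at $q$.
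\item[(b)] If $\bC_0$ is critical, let $\kappa\ge0$ be the multiplicity of $\bH(e)$ in $\bC_0$. Then
\[
T=\sum_{j:\,\nu_j\ne e}\cur{M_j}+S,\qquad \partial S=(\kappa+k)\cur\Gamma-k\cur W,
\]
with additive masses. The $M_j$ are as in {\rm(a)}, and the tangent cone to $S$ at $q$ is $\kappa\cur{\bH(e)}$. If $\kappa=0$, then $S$ is a sum of $k$ minimal graphs over the thin region between the projections of $\Gamma$ and $W$ onto the hyperplane containing $\bH(e)$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{c:dense}
Let $p$ be odd. Near every point of a relatively open dense subset of $W$, the current $T$ is a finite sum of $C^{1,\alpha}$ minimal hypersurfaces, each with boundary $W$ or without boundary.
\end{corollary}

The next example shows that ``dense'' cannot be replaced by ``of full measure'', even for smooth $W$.

\begin{proposition}\label{p:example}
Let $k<p/2$ and let $K\subset V$ be closed. There is a minimizer with smooth boundary $W$ for which $\Gamma=V$ and $\Gamma\cap W=K$.
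\end{proposition}

The closest earlier result is due to David \cite{Dav}. For two-dimensional sliding almost minimal sets close to two half-planes meeting at $120^\circ$, he found the picture of Theorem \ref{t:any}(b): two main faces and a thin third one. This corresponds to $m=2$, $p=3$, where all multiplicities equal one. De Lellis and Glaudo \cite{DG} have classified the boundary cones of soap films in $\R^3$. For integral currents of higher codimension, density of the regular boundary points is the main theorem of \cite{DDHM}.

Our results have the following limits. For even $p$ we do not treat points whose tangent cone is a hyperplane with multiplicities $p/2$ and $p/2-k$ on the two sides of $V$. We do not decompose $S$ further when $\kappa\ge1$. We work in Euclidean space, and we make no claim that $\alpha$ or the bound $m-2$ is optimal.

\subsection{Uniqueness of tangent cones}
The structural results rest on the following decay estimate.

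\begin{theorem}\label{t:unique}
Under the assumptions of Theorem \ref{t:any}, $\bC_0$ is the only tangent cone to $T$ at $q$, and
\[
\dist(q'-q,\spt\bC_0)\le C|q'-q|^{5/4}\qquad\text{for all }q'\in\spt T\text{ near }q .
\]
\end{theorem}

\subsection{Plan of the paper and description of the strategy}
Section \ref{s:prelim} collects known results and introduces the set $Z$ of points of high density, which will turn out to be $\Gamma$. To compare points on $W$ with points off $W$ we use a monotonicity formula that accounts for the exterior cone over the boundary, an idea taken from \cite{EWW}. Section \ref{s:cones} classifies the boundary cones with $(m-1)$-dimensional spine, and Section \ref{s:decay} states the decay theorem.

The proof of that theorem follows the scheme of Simon \cite{Sim}, as adapted to multiplicities in \cite{DHMSS}. We measure the distance to a book in the uniform norm, so that sheets can be matched with pages by a connectedness argument (Section \ref{s:graph}).

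Three points are specific to the boundary. First, the Hardt--Simon estimate acquires the term $k|x|-\sigma\cdot x$, where $x$ is the displacement of the junction from $W$ (Proposition \ref{p:HS}). The junction can therefore move only in the direction $\sigma$, which gives a one-sided constraint. Second, the force that $T$ exerts on $W$ is at most $k$, which gives an inequality for the flux of the blow-up. Third, this inequality is an equality where the junction has left $W$. That requires control of the direction of the force inside a layer which the blow-up does not see (Lemma \ref{l:force}). Together these facts identify the blow-up with a solution of the Signorini problem (Section \ref{s:blow}), and the decay follows in Section \ref{s:linear}. The Signorini problem is known to arise in a similar way for minimal surfaces with thin obstacles \cite{FS}.

In Section \ref{s:structure} we iterate the decay down to the scale at which the junction visibly leaves $W$, and apply the interior theory below that scale.

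\section{Preliminaries}\label{s:prelim}

\subsection{Notation}
Points are written $q=(x,y)\in\R^2\times V$, and $x$ is identified with $(x,0)$. We set $Q_r=\{|x|<r,\ |y|<r\}$ and denote balls by $\bB_r(q)$. The density of $\|T\|$ is $\Theta$. The unit normal to $T$ is $n$, and $n_V$ is its component in $V$. For a book, $n_j$ is $\nu_j$ rotated by $\pi/2$, and $(t,y)$ are the coordinates of the point $(t\nu_j,y)\in\bH_j$. Integrals over $W$ and $V$ are taken with respect to $\cH^{m-1}$.

If $T=T'+T''$ with additive masses and $T$ is minimizing, then so is $T'$. A minimizer $\modp$ is also minimizing among integer rectifiable currents with the same boundary.

\subsection{Known results}
We use the following facts.

\smallskip\noindent
(K1) \emph{Compactness} \cite[Proposition 5.2]{DHMS}. A sequence of minimizers with locally bounded masses, whose boundaries are empty or converge in $C^2$, has a subsequence converging to a minimizer, both $\modp$ and as varifolds. The proof for nonempty boundaries is the same, after adding thin strips that join the boundaries.

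\smallskip\noindent
(K2) \emph{Sheeting} \cite[Theorem 4.5]{W86}. Suppose that a minimizer without boundary lies in a sufficiently thin slab over a disc and projects onto the disc with multiplicity $\kappa$ $\modp$, where $1\le\kappa<p/2$. Then over a smaller disc it is a sum of $\kappa$ smooth minimal graphs of small slope, any two of which are disjoint or equal.

\smallskip\noindent
(K3) \cite[Lemma 9.5]{DHMSS}. If a minimizer has no boundary $\modp$ and $\Theta<p/2$ in an open set, then $\partial T=0$ there.

\smallskip\noindent
(K4) \emph{Interior regularity} (\cite[Theorem 1.10 and Section 13]{DHMSS}, \cite{MW}). Let $\bC^+=\sum_{j=1}^p\cur{\bH(\nu_j)}$ satisfy $\sum_j\nu_j=0$ and not lie in a hyperplane. There are $\theta\in(0,1)$ and $C$ with the following property. If a minimizer without boundary in $\bB_1$ is sufficiently close to $\bC^+$ as a varifold, then in $\bB_{1/10}$ the set $\{\Theta\ge p/2\}$ is a graph over $V$ with $C^{1,\theta}$ norm at most $C$. Moreover $T$ is a sum of $p$ minimal hypersurfaces of class $C^{1,\theta}$ bounded by this graph. They converge in $C^1$ to the pages as $T$ tends to $\bC^+$.

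\smallskip\noindent
(K5) \emph{Integral hypercurrents} \cite{W83,HS}. If $T$ is an area minimizing integral current in a ball and $\partial T=\ell\,\partial R$, with $R$ integral and $\ell\ge1$, then $T$ is a sum of $\ell$ minimizers with boundary $\partial R$ and additive masses. (Write $T=\ell R+\partial\cur f$ and take $R+\partial\cur{\lfloor(f+i)/\ell\rfloor}$, $0\le i<\ell$.) If the boundary is a $C^{1,\alpha}$ submanifold of multiplicity one, then near each boundary point either the density is $1/2$ and the current is a $C^{1,\alpha}$ hypersurface with boundary, or its support is an analytic hypersurface.

\smallskip\noindent
(K6) \emph{The Signorini problem} \cite{AC}. Let $g$ be a continuous $H^1$ function on a half ball in $\{t\ge0\}\subset\R^m$, with $g\ge0$ on $\{t=0\}$. Assume that $\int\nabla g\cdot\nabla\varphi\ge0$ for all test functions $\varphi\ge0$, with equality if $\spt\varphi$ does not meet $\{t=0,\ g=0\}$. Then the $C^{1,1/2}$ norm of $g$ in a smaller half ball is at most $C\|g\|_\infty$.

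\subsection{First variation and monotonicity}
Push $T$ forward by the flow of a vector field $Y$, and add $k$ copies of the strip swept by $W$. Comparison with this current gives $|\delta T(Y)|\le k\int_W|Y^\perp|$. Hence
\begin{equation}\label{e:fv}
\delta T(Y)=\int\dv_TY\,d\|T\|=\int_WY\cdot\eta,\qquad \eta\perp W,\quad|\eta|\le k .
\end{equation}
In a ball in which $W$ is a graph of small slope, choose a half-hypersurface $H$ of controlled area with $\partial\cur H=\cur W$. Then $T+k\cur H=\partial\cur f$ $\modp$ for an integer valued $f$ with $|f|\le p/2$. Replacing $f$ by $0$ in smaller balls gives
\begin{equation}\label{e:mass}
\|T\|(\bB_r(q))\le C(m,p)\,r^m .
\end{equation}

Given $z$, let $w(q)$ be the component of $q-z$ normal to $W$ at $q\in W$, and set
\[
\mathcal I(z,r)=\int_{\bB_r(z)}\frac{|(q-z)\cdot n|^2}{|q-z|^{m+2}}\,d\|T\|,\qquad
\mathcal D(z,r)=\int_0^r\frac{d\rho}{\rho^{m+1}}\int_{W\cap\bB_\rho(z)}\big(k|w|-\eta\cdot w\big).
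\]
Both are nonnegative. Define
\[
\Theta^*:=\Theta+\tfrac k2\mathbf 1_W,\qquad Z:=\{\Theta^*\ge p/2\}.
\]
Suppose that near $z$ the boundary $W$ is a graph with second derivatives bounded by $\beta$, that $\beta r$ is small, and that $D:=\dist(z,W)\le r$. We prove in Appendix \ref{a:mono} that
\begin{equation}\label{e:mono}
\mathcal I+\mathcal D+\omega_m\Theta^*(z)+k\omega_{m-1}\frac Dr\le\frac{\|T\|(\bB_r(z))}{r^m}+\frac{k\omega_m}2+C\frac{D^3}{r^3}+C\beta r .
\end{equation}
In particular $\Theta^*$ is upper semicontinuous, also along converging sequences of minimizers.

\begin{lemma}\label{l:ordinary}
The set $Z$ is closed, $\partial T=0$ outside $Z\cup W$, and every point of $W\setminus Z$ is ordinary.
\end{lemma}

\begin{proof}
The first two claims follow from semicontinuity and (K3). Near $q\in W\setminus Z$, the flat cycle $\partial T$ is supported in $W$. By the constancy theorem it equals $\ell\cur W$, with $\ell\equiv-k$ modulo $p$. Almost every small circle around $W$ in a normal plane meets $T$ at least $|\ell|$ times, counting multiplicity. The coarea formula gives $\Theta(q)\ge|\ell|/2$. Since $\Theta(q)<N/2$, we get $|\ell|<p-k$, and so $\ell=-k$.
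\end{proof}

\section{Tangent cones}\label{s:cones}

By (K1) and monotonicity, tangent cones exist at every $q\in W$. They are minimizers with boundary $V=T_qW$. By the stratification theorem \cite{W97}, the points of $W$ at which no tangent cone is invariant under translations along $V$ form a set of dimension at most $m-2$.

\begin{proposition}\label{p:cones}
Let $\bC$ be a minimizing cone with boundary $V$ which is invariant along $V$. Then one of the following holds:
\begin{itemize}
\item[(i)] $\Theta_{\bC}(0)<N/2$;
\item[(ii)] $\bC$ is an admissible book, possibly after reversing the orientation of $V$ if $k=p/2$;
\item[(iii)] $p$ is even, and $\bC$ is a hyperplane with multiplicities $p/2$ and $p/2-k$ on the two sides of $V$.
\end{itemize}
Moreover, a critical book does not lie in a hyperplane.
\end{proposition}

\begin{proof}
By the constancy theorem $\modp$ we can write $\bC=\sum_i\pm\kappa_i\cur{\bH(\nu_i)}$, with distinct $\nu_i$ and $1\le\kappa_i\le p/2$. The cross-section of $\bC$ is minimizing.

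Two rays with opposite signs must be antipodal, since otherwise we could cut the corner between them. If such a pair exists there is thus no third ray. The boundary condition then gives $|\kappa_1-\kappa_2|=k$. Hence $\Theta_\bC(0)=\max_i\kappa_i-k/2$, and (i) or (iii) holds.

Suppose now that all signs agree, and let $J=\sum_i\kappa_i$. If $J>p$, any $p$ of the $J$ rays, counted with multiplicity, form a minimizing cycle $\modp$. Their directions therefore sum to zero. Exchanging one ray at a time shows that all directions coincide, which is absurd. So $J\in\{k,N\}$. If $J=k<N$ we are in case (i). Otherwise $\bC$ is a book, and \eqref{e:fv} gives $|\sigma|\le k$. If some page has multiplicity $p/2$, then $|\sigma|\ge p/2-(N-p/2)=k$, and equality forces (iii).

Finally, if a book with $|\sigma|=k$ lies in a hyperplane, its two multiplicities have sum $p-k$ and difference $k$. One of them is $p/2$, so the book is not admissible.
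\end{proof}

Consequently (K4) applies to $\bC^+:=\bC+k\cur{\bH(e)}$ whenever $\bC$ is critical.

\section{Excess decay}\label{s:decay}

Fix an admissible book $\bC_0$. From now on constants depend only on $m$, $p$ and $\bC_0$, unless stated otherwise. The distance between two books is $|\bC-\bC'|=\max_j|\nu_j-\nu_j'|$. We fix a small $\delta_0$ such that every book within $2\delta_0$ of $\bC_0$ has the following properties, for some $c>0$.
\begin{itemize}
\item If $\bC_0$ is not critical, then $|\sigma|\le k-c$.
\item If $\bC_0$ is critical, then $\sum_j(x\cdot n_j)^2\ge c|x|^2$ for all $x\in\R^2$.
\end{itemize}

\begin{definition}\label{d:close}
Let $\bC$ be an admissible book. A minimizer $T$ in $Q_1$ is \emph{$(\bC,\eps)$-close} if:
\begin{itemize}
\item[(F1)] $W$ is the graph over $\{|y|<1\}$ of a map $b$ with $b(0)=0$, $Db(0)=0$ and $|D^2b|\le\eps^2$;
\item[(F2)] $\spt T$ lies within distance $\eps$ of $\spt\bC$;
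\item[(F3)] in $\{|x|>1/2\}$, $T$ is the sum of $N$ minimal graphs $\{(t\nu_j+u_j(t,y)n_j,y)\}$, oriented like the $\bH_j$, with $|u_j|\le\eps$.
\end{itemize}
\end{definition}

\begin{theorem}[Decay estimate]\label{t:decay}
There are positive constants $\rho<1/4$, $c_*$, $\eps_0$ and $C$ with the following property. Let $T$ be $(\bC,\eps)$-close, with $|\bC-\bC_0|\le\delta_0$ and $\eps\le\eps_0$. Assume that $Z$ contains a point $(x,0)$ with $|x|\le c_*\eps$. Then the dilation of $T$ by the factor $1/\rho$ is $(\bC',\rho^{1/4}\eps)$-close, for an admissible book $\bC'$ with $|\bC'-\bC|\le C\eps$.
\end{theorem}

In Sections \ref{s:graph} and \ref{s:HS} we assume that $T$ is $(\bC,\eps)$-close, that $|\bC-\bC_0|\le\delta_0$, and that $\eps$ is small. We write $L=\log(1/\eps)$ and $z=(x_z,y_z)$.

\section{Graphical parametrization}\label{s:graph}

\begin{lemma}\label{l:graph}
There is a constant $\Lambda\ge1$ such that the representation {\rm(F3)} extends to $Q_{7/8}\cap\{|x|>\Lambda\eps\}$, with
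\begin{equation}\label{e:graph}
|u_j|+t|\nabla u_j|\le C\eps .
\end{equation}
In particular $Z\cap Q_{7/8}\subset\{|x|\le\Lambda\eps\}$.
\end{lemma}

\begin{proof}
We work in $Q_{15/16}$. At distance $t\ge\Lambda\eps/2$ from $V$ the current has no boundary $\modp$. By (F2) it lies within $C(\delta_0+1/\Lambda)t$ of the pages of $\bC_0$. The part near a given page projects onto that page with constant multiplicity $\modp$. By (F3) this constant is the multiplicity of the page in $\bC_0$, which is less than $p/2$. For $\delta_0$ small and $\Lambda$ large, (K2) applies in balls of radius comparable to $t$. The local graphs are ordered, so they patch together and continue the graphs of (F3).

Fix $y$. Let $\phi(t)$ be the polar angle of the point of the $j$-th sheet over $y$ with $|x|=t$, and let $\phi_i$ be the polar angle of $\nu_i$. By (F2),
\[
\phi(t)\in A_t:=\bigcup_{i=1}^N[\phi_i-2\eps/t,\ \phi_i+2\eps/t].
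\]
The sets $A_t$ grow as $t$ decreases. So $\phi([t,3/4])$ is a connected subset of $A_t$, and by (F3) it meets the component containing $\phi_j$. Hence $|\phi(t)-\phi_j|\le4N\eps/t$, which gives $|u_j|\le C\eps$. The gradient bound follows from interior estimates for the minimal surface equation. Only sheets near the same page of $\bC_0$ can meet, so $\Theta<p/2$ in the graphical region.
\end{proof}

\begin{lemma}[No holes]\label{l:holes}
For every $|y|<7/8$ there is $z\in Z\cap Q_{7/8}$ with $y_z=y$.
\end{lemma}

\begin{proof}
Otherwise $Z$ misses $\{|x|<7/8\}\times U$ for a small ball $U\ni y$. There $\partial T=-k\cur W$ by Lemma \ref{l:ordinary}. But the circle $\{|x|=3/4\}\times\{y\}$ crosses $N$ coherently oriented sheets, so the multiplicity of $\partial T$ must be $N$.
\end{proof}

\section{Hardt--Simon type estimates}\label{s:HS}

\subsection{The main estimate}
\begin{proposition}\label{p:HS}
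For every $z\in Z\cap Q_{5/8}$,
\begin{equation}\label{e:HS}
\mathcal I(z,\tfrac15)+\mathcal D(z,\tfrac15)+\big(k|x_z|-\sigma\cdot x_z\big)\le C\eps^2 .
\end{equation}
\end{proposition}

All three terms are nonnegative, because $|\sigma|\le k$.

\begin{proof}
Let $f(q)=\psi^2(|q-z|)$, where $\psi$ is smooth and nonincreasing, equals $1$ on $[0,1/5]$, and vanishes on $[1/4,\infty)$. As in \cite{Sim} we test the first variation with $Y=fx$. Since $|x|\le\eps^2$ on $W$, we have $|\delta T(Y)|\le C\eps^2$. With $G:=-x\cdot\nabla f$,
\[
\dv_TY=f(1+|n_V|^2)-G-(x\cdot n)(n\cdot\nabla f).
\]
By Lemma \ref{l:graph}, $|x\cdot n|\le C\eps$ almost everywhere and $|x_z|\le C\eps$. Also
\[
|n\cdot\nabla f|\le C\sqrt f\,\big(|x\cdot n|+|x_z|+|n_V|\big).
\]
So the last term of $\dv_TY$ is at most $f|n_V|^2+C\eps^2$ in absolute value. It follows that
\[
\int f\,d\|T\|\le\int G\,d\|T\|+C\eps^2 .
\]
The same computation for $\bC$ gives $\int f\,d\|\bC\|=\int G\,d\|\bC\|$.

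Now $G$ is the product of $x\cdot(x-x_z)$ and a smooth function of $|q-z|^2$. Thus $|G|\le C\eps^2$ on $\{|x|\le2\Lambda\eps\}$. Elsewhere $|G|\le Ct^2$, and $G$ changes by at most $C\eps^2$ when a point of $\bH_j$ is moved by $u_jn_j$. The area element of each sheet is $1+O(\eps^2/t^2)$. Hence the integrals of $G$ with respect to $\|T\|$ and $\|\bC\|$ differ by at most $C\eps^2$, and
\[
\int f\,d\|T\|\le\int f\,d\|\bC\|+C\eps^2 .
\]
Since $f$ is an average of the indicator functions of the balls $\bB_r(z)$ with $r\in[1/5,1/4]$, for one such $r$ we have
\[
\frac{\|T\|(\bB_r(z))}{r^m}\le\frac{\|\bC\|(\bB_r(z))}{r^m}+C\eps^2\le\frac{N\omega_m}2+\omega_{m-1}\frac{\sigma\cdot x_z}r+C\eps^2 .
\]
Insert this in \eqref{e:mono}, and use $\Theta^*(z)\ge p/2$ and $D=|x_z|+O(\eps^2)$.
\end{proof}

\begin{corollary}\label{c:grad}
After enlarging $\Lambda$, for $z\in Z\cap Q_{5/8}$ and $\Lambda\eps\le t\le1/2$,
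\begin{equation}\label{e:grad}
|u_j(t,y_z)-x_z\cdot n_j|+t|\nabla u_j(t,y_z)|\le C\eps\,t\log(1/t).
\end{equation}
If $\bC_0$ is critical, then for $z,z'\in Z\cap Q_{5/8}$ and $s=\max\{|y_z-y_{z'}|,\eps\}$,
\begin{equation}\label{e:loglip}
|x_z-x_{z'}|\le C\eps\,s\log(2/s).
\end{equation}
\end{corollary}

\begin{proof}
Put $v=u_j-x_z\cdot n_j$ and $\zeta=(x_z\cdot\nu_j,y_z)$. Let $r$ be the distance from $\zeta$ in the variables $(t,y)$. On the $j$-th sheet, $|(q-z)\cdot n|$ is comparable to $|v-r\partial_rv|$. Consider the cone $K=\{t-x_z\cdot\nu_j\ge r/2\}$, which lies in the graphical region for $C\eps\le r\le1/8$. By \eqref{e:HS},
\[
\int_{K\cap\{C\eps\le r\le1/8\}}r^{2-m}\,|\partial_r(v/r)|^2\le C\eps^2 .
\]
Let $F(r)$ be the $L^2$ norm of $v/r$ on $K\cap\partial B_r(\zeta)$, taken with respect to the angular variables. Then $F(1/8)\le C\eps$ by \eqref{e:graph}. Integration in $r$ and the Cauchy--Schwarz inequality give $F(r)\le C\eps\log(1/r)$. Interior estimates for $v$ in $B_{t/4}((t,y_z))$ now give \eqref{e:grad} for $t\le1/16$. For larger $t$ it follows from \eqref{e:graph}.

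By Lemma \ref{l:holes} the gradient bound holds over every $|y|<5/8$. If $\Lambda s\le1/2$, apply \eqref{e:grad} with $t=\Lambda s$ to $z$ and to $z'$. This bounds $(x_z-x_{z'})\cdot n_j$ for every $j$, and \eqref{e:loglip} follows from the choice of $\delta_0$. If $\Lambda s>1/2$, then \eqref{e:loglip} follows from Lemma \ref{l:graph}.
\end{proof}

\subsection{The force along the boundary}
\begin{lemma}\label{l:force}
Let $\bC_0$ be critical, let $z\in Z\cap Q_{1/2}$, and set $a=\sigma/|\sigma|$. Then
\begin{equation}\label{e:tilt}
\int_{\bB_{5\Lambda\eps}((0,y_z))}|n_V|\,d\|T\|\le C\eps^{m+1}L .
\end{equation}
If moreover $|x_z|\ge c\eps$ for some $c>0$, then, with $W_z:=W\cap\{|y-y_z|<\eps\}$,
\begin{equation}\label{e:force}
\int_{W_z}(k+a\cdot\eta)\le C_c\,\eps^{m+1}L^2 .
\end{equation}
\end{lemma}

\begin{proof}
For a unit vector $v\in V$ choose $z'\in Z$ over $y_z+\eps v$. By \eqref{e:loglip},
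\[
\eps|v\cdot n|\le|(q-z)\cdot n|+|(q-z')\cdot n|+C\eps^2L .
\]
On the ball in \eqref{e:tilt}, the squares of the first two terms have integral at most $C\eps^{m+4}$, by \eqref{e:HS}. With \eqref{e:mass} this proves \eqref{e:tilt}.

For \eqref{e:force} we first show that $\eta$ is almost constant on $W_z$. By (F1), on $W_z$ we have $|w|\ge c\eps/2$ and
\[
\hat w:=w/|w|=-x_z/|x_z|+O_c(\eps).
\]
Restrict the outer integral in $\mathcal D$ to $\rho\in[3\Lambda\eps,4\Lambda\eps]$. Since $|\eta-k\hat w|^2\le2k(k-\eta\cdot\hat w)$, estimate \eqref{e:HS} gives
\begin{equation}\label{e:const}
\int_{W_z}\big(k-\eta\cdot\hat w+|\eta-k\hat w|^2\big)\le C_c\,\eps^{m+1}.
\end{equation}

Next we identify the constant. Let $v\in\R^2$ be a unit vector and take
\[
Y=\chi(|x-x_z|)\,\varphi(y)\,v .
\]
Here $\chi$ and $\varphi$ are cut-off functions at scale $\eps$, with $\chi=1$ on $[0,3\Lambda\eps]$, $\chi=0$ beyond $4\Lambda\eps$, and $\varphi$ supported in $\{|y-y_z|<\eps\}$.

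Where $\chi=1$ we have $|\dv_TY|\le C|n_V|/\eps$, while the divergence of $Y$ along the translated book $z+\bC$ vanishes. Where $0<\chi<1$, estimate \eqref{e:grad} shows that the sheets lie within $C\eps^2L$ of the pages of $z+\bC$, with slope at most $C\eps L$. Together with \eqref{e:tilt}, this shows that the first variations of $T$ and $z+\bC$ along $Y$ differ by at most $C\eps^mL$. That is,
\[
\Big|\int_W\varphi\,v\cdot(\eta+\sigma)\Big|\le C\eps^mL .
\]
Comparison with \eqref{e:const} gives $|\sigma+k\hat w|\le C_c\eps L$, and hence $|a+\hat w|\le C_c\eps L$. Finally,
\[
k+a\cdot\eta=(k-\eta\cdot\hat w)+(a+\hat w)\cdot(\eta-k\hat w)+\tfrac k2|a+\hat w|^2 .
\]
Integrating this identity and using \eqref{e:const} yields \eqref{e:force}.
\end{proof}

\section{Blow-up}\label{s:blow}

In this section $T_i$ is $(\bC_i,\eps_i)$-close, with $|\bC_i-\bC_0|\le\delta_0$, $\bC_i\to\bC$ and $\eps_i\to0$. We write $Z_i$, $\sigma_i$, $u_j^i$ for the associated objects, and $\sigma=\sigma(\bC)$. Passing to a subsequence, we assume that
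\[
\lambda:=\lim_i\frac{k-|\sigma_i|}{\eps_i}\in[0,\infty]
\]
exists. Suppose that $z_i\in Z_i\cap Q_{1/2}$ and $x_{z_i}/\eps_i\to X$. By \eqref{e:HS},
\begin{equation}\label{e:X}
k|X|=\sigma\cdot X,\qquad\text{and }X=0\text{ if }\lambda=\infty .
\end{equation}
If $\lambda<\infty$, then $\bC$ is critical, and so is $\bC_0$.

\subsection{The picture at scale $\eps$}
\begin{lemma}\label{l:micro}
With $z_i$ and $X$ as above, the varifolds of $(T_i-z_i)/\eps_i$ converge to $\|\bC\|$ if $X=0$. If $X\ne0$, then $\bC$ is critical, $X=-|X|e$, and the limit is $\|\bC\|$ plus $k$ copies of the strip $\{se:0<s<|X|\}\times V$. Limits of points of the supports belong to the support of the limit.
\end{lemma}

\begin{proof}
The claims about $\bC$ and $X$ follow from \eqref{e:X}. By \eqref{e:fv} and \eqref{e:mass}, a subsequence converges to an integral varifold $\mathbf L$ that is stationary off $-X+V$. By \eqref{e:grad}, $\mathbf L$ coincides with $\|\bC\|$ outside a large tube around $V$.

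For $y\in V$ choose $z_i'\in Z_i$ over $y_{z_i}+\eps_iy$. Then $(z_i'-z_i)/\eps_i\to(0,y)$. This follows from \eqref{e:loglip} if $\bC_0$ is critical, and from \eqref{e:HS} otherwise. The bound on $\mathcal I(z_i',1/5)$ then shows that $(q-y)\cdot n=0$ almost everywhere on $\mathbf L$, for every $y\in V$. So the tangent planes of $\mathbf L$ contain $V$ and $x$.

Test stationarity with $fv$, for $v\in V$, and with $fx$. This shows that $\mathbf L$ is invariant along $V$, and that its cross-section is invariant under radial transport away from the point $-X$. Every point outside the segment $[0,-X]$ can be moved radially outwards without meeting $-X$. Hence $\mathbf L-\|\bC\|$ is a constant multiple $\mu$ of the strip. If $X\ne0$, stationarity along $V$ gives $\sigma+\mu e=0$, so $\mu=k$.

The last claim follows from the interior monotonicity formula, since $-X+V\subset\spt\mathbf L$.
\end{proof}

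\subsection{The linear problem}
Let $H=\{(t,y):0<t<1/2,\ |y|<1/2\}$. By \eqref{e:graph} and \eqref{e:grad}, a subsequence of $u_j^i/\eps_i$ converges to a harmonic function $h_j$ on $H$ with
\[
|h_j|\le C,\qquad|\nabla h_j|\le C\log(1/t).
\]
Thus $h_j\in H^1(H)$, and $h_j$ is continuous up to $\{t=0\}$. By the same gradient bound, the convergence is uniform on $\{t\ge\Lambda\eps_i\}$. If $y_{z_i}\to y$ and $x_{z_i}/\eps_i\to X$, then \eqref{e:grad} gives
\begin{equation}\label{e:trace}
h_j(0,y)=X\cdot n_j\qquad\text{for all }j .
\end{equation}

\begin{proposition}\label{p:linear}
There is a continuous function $\tau\ge0$ on $\{|y|<1/2\}$ such that $|x_{z_i}|/\eps_i\to\tau(y)$ whenever $z_i\in Z_i\cap Q_{1/2}$ and $y_{z_i}\to y$. If $\lambda=\infty$, then $\tau=0$ and $h_j(0,\cdot)=0$.

If $\lambda<\infty$, set
\[
c_j=\frac{\sigma\cdot n_j}k,\qquad I=\sum_jc_j^2,\qquad g=\frac1I\sum_jc_jh_j .
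\]
Then $h_j(0,\cdot)=c_j\tau$ and $g(0,\cdot)=\tau$. Moreover $g-\lambda t/I$ satisfies the hypotheses of {\rm(K6)}.
\end{proposition}

\begin{proof}
The case $\lambda=\infty$ follows from \eqref{e:X}, \eqref{e:trace} and Lemma \ref{l:holes}. Let $\lambda<\infty$. Then $I\ge c>0$, and every limit $X$ is a nonnegative multiple of $\sigma/k$. By \eqref{e:trace} this multiple is $g(0,y)$, which proves the claims about $\tau$ and the traces.

Let $\varphi(t,y)\ge0$ be smooth, with compact support in $\{t<1/2,\ |y|<1/2\}$, and independent of $t$ near $t=0$. Test \eqref{e:fv} for $T_i$ with $Y=\varphi(|x|,y)\,a_i$, where $a_i=\sigma_i/|\sigma_i|$. We drop the index $i$ in this computation.

On $\{|x|\le2\Lambda\eps\}$ we have $|\dv_TY|\le C|n_V|$. By \eqref{e:tilt} and a covering argument, this region contributes $O(\eps^2L)$. On the $j$-th sheet, Taylor expansion and \eqref{e:grad} give
\[
\dv_TY=(a\cdot\nu_j)\,\partial_t\varphi+(a\cdot n_j)\,\nabla u_j\cdot\nabla\varphi+O(\eps^2L^2).
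\]
The first terms, integrated and summed over $j$, give $-|\sigma|\int_V\varphi$. Therefore
\[
\int_W\varphi\,(k+a\cdot\eta)=(k-|\sigma|)\int_V\varphi+\sum_j(a\cdot n_j)\int_{\{t>\Lambda\eps\}}\nabla u_j\cdot\nabla\varphi+O(\eps^2L^2).
\]
The left side is nonnegative because $|\eta|\le k$. If $\spt\varphi\cap V\subset\{\tau>0\}$, then \eqref{e:force} and a covering argument show that it is $O(\eps^2L^2)$. Divide by $\eps$ and pass to the limit. We obtain
\begin{equation}\label{e:flux}
I\int_H\nabla g\cdot\nabla\varphi+\lambda\int_V\varphi\ge0,
\end{equation}
with equality if $\spt\varphi\cap V\subset\{\tau>0\}$. By approximation this holds for all test functions $\varphi\ge0$. Since $\int_H\nabla t\cdot\nabla\varphi=-\int_V\varphi$, this is the last claim.
\end{proof}

\section{Decay for the linear problem and proof of Theorem \ref{t:decay}}\label{s:linear}

\begin{lemma}\label{l:lindecay}
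In the setting of Proposition \ref{p:linear}, assume that $\tau(0)=0$, and let $a_j=\partial_th_j(0,0)$. Then $|a_j|\le C$, and for small $\rho$
\[
|h_j-a_jt|+\tau\le C\rho^{3/2}\qquad\text{on }\{t\le2\rho,\ |y|\le2\rho\}.
\]
The constant $C$ is independent of $\lambda$. If $\lambda<\infty$, then $\sum_jc_ja_j\le\lambda$.
\end{lemma}

\begin{proof}
If $\lambda=\infty$, use odd reflection. Let $\lambda<\infty$, and let $A$ be a constant with $|g|\le A$. We claim that the $C^{1,1/2}$ norm of $g$ near the origin is bounded independently of $\lambda$.

If $\lambda/I\le16A(m-1)$, this is (K6). Otherwise fix $|y_0|<1/4$ and consider, on $\{t<1/4,\ |y-y_0|<1/4\}$, the harmonic function
\[
P=16A\big(|y-y_0|^2+(m-1)\,t(1-t)\big).
\]
We have $g\le P$ on the top and on the lateral boundary. A positive maximum of $g-P$ would therefore lie in $\{t=0,\ \tau>0\}$. There $\partial_tg=\lambda/I>\partial_tP$, which is impossible at a maximum. So $\tau(y_0)\le P(0,y_0)=0$, and the claim follows by odd reflection.

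The functions $h_j-c_jg$ are bounded, harmonic, and vanish on $\{t=0\}$, so they are smooth. Since $\tau\ge0=\tau(0)$, we also have $\nabla_yg(0,0)=0$. This gives the expansion. Finally, \eqref{e:flux} implies $\sum_jc_ja_j=I\,\partial_tg(0,0)\le\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:decay}]
Choose $\rho$ so small that $C\rho^{3/2}\le\rho^{5/4}/2$, where $C$ is the constant of Lemma \ref{l:lindecay}. If no $c_*$ and $\eps_0$ have the stated property, there is a sequence of counterexamples as in Section \ref{s:blow}, with $\tau(0)=0$.

Rotate the $j$-th page of $\bC_i$ towards $n_j$ by the angle $\eps_ia_j$, and call the resulting book $\bC_i'$. If $\lambda=\infty$, then $|\sigma(\bC_i')|\le|\sigma_i|+C\eps_i\le k$ for large $i$. If $\lambda<\infty$, then
\[
|\sigma(\bC_i')|=k-\lambda\eps_i+\eps_i\sum_jc_ja_j+o(\eps_i)\le k+o(\eps_i).
\]
In this case a further rotation of the pages by angles $-s_ic_j$, with a suitable $s_i=o(\eps_i)$, gives $|\sigma(\bC_i')|\le k$, because $I>0$. So $\bC_i'$ is admissible and $|\bC_i'-\bC_i|\le C\eps_i$.

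In $Q_\rho\cap\{|x|>2\Lambda\eps_i\}$, the $j$-th sheet is a graph over the $j$-th page of $\bC_i'$ of height at most $(C\rho^{3/2}+o(1))\eps_i$. This follows from Lemma \ref{l:lindecay} and uniform convergence.

Now let $q=(x,y)\in\spt T_i\cap Q_\rho$ with $|x|\le2\Lambda\eps_i$, and choose $z\in Z_i$ over $y$. By Lemma \ref{l:micro} and Proposition \ref{p:linear}, uniformly in $q$,
\[
\dist(q,\spt\bC_i)\le|x_z|+o(\eps_i)\le(C\rho^{3/2}+o(1))\eps_i .
\]
Replacing $\bC_i$ by $\bC_i'$ changes this distance by $O(\eps_i^2)$.

Thus (F2) and (F3) hold for the dilated current, with $\rho^{1/4}\eps_i$ in place of $\eps$. So does (F1), since $\rho\eps_i^2\le(\rho^{1/4}\eps_i)^2$. This is a contradiction.
\end{proof}

\section{Proofs of the structure theorems}\label{s:structure}

\subsection{Proof of Theorems \ref{t:any} and \ref{t:unique}}
Let $q=0$. The \emph{special directions} are the vectors $\nu_j$ of $\bC_0$ and, if $\bC_0$ is critical, the vector $e$. Fix $\vartheta>0$ much smaller than the angles between distinct special directions. Then fix a small $\eps_*>0$, depending on $\vartheta$.

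By (K1) and (K2), after a dilation $T$ is $(\bC_0,\eps_*)$-close around every $q_0\in W\cap Q_2$. Here we use coordinates centered at $q_0$, slightly rotated so that $T_{q_0}W=V$.

\medskip\emph{Step one: iteration.}
Let $z\in Z\cap Q_1$, let $q_0\in W$ be its nearest point, and put $D=|z-q_0|$. Set
\[
r_l=\rho^l,\qquad\eps_l=\eps_*r_l^{1/4}.
\]
Let $l(z)\le\infty$ be the first index with $D>c_*\eps_lr_l$. By Theorem \ref{t:decay}, for every finite $l\le l(z)$ the current is $(\bC_l,\eps_l)$-close around $q_0$ at scale $r_l$. The books satisfy $|\bC_{l+1}-\bC_l|\le C\eps_l$, so they all stay within $C\eps_*$ of $\bC_0$.

We have $l(z)=\infty$ exactly when $z\in W$. In that case the $\bC_l$ converge to an admissible book, with error $C\eps_l$. By Lemma \ref{l:graph} and \eqref{e:mass}, this book is the unique tangent cone at $z$. Taking $z=0$ proves Theorem \ref{t:unique}.

If $\bC_0$ is not critical, \eqref{e:HS} gives $D\le C\eps_l^2r_l$ at every step. The iteration never stops, and $Z\subset W$.

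Suppose that $z\notin W$, and write $r=r_{l(z)}$, $\eps=\eps_{l(z)}$. Then
\begin{equation}\label{e:stop}
c_*\eps r<D\le\Lambda\eps r,\qquad\eps\log(1/\eps)\le CD^{1/6}.
\end{equation}
The second inequality holds because $r\ge\eps^4$, so that $D\ge c_*\eps^5$. By Lemma \ref{l:micro}, if $\eps_*$ is small enough, then $(T-z)/D$ is as close as we wish to $\bC_0^+$ in $\bB_1$. So (K4) applies in $\bB_D(z)$.

\medskip\emph{Step two: $Z$ is a $C^{1,\alpha}$ graph.}
Let $\alpha=\theta/13$, with $\theta$ from (K4). We claim that for each $z\in Z\cap Q_1$ there is an $(m-1)$-plane $V_z$, within $CD^\alpha$ of $T_{q_0}W$, such that
\begin{equation}\label{e:holder}
\dist(z'-z,V_z)\le C|z'-z|^{1+\alpha}\qquad\text{for all }z'\in Z\cap\bB_{1/4}(z).
\end{equation}
Put $s=|z'-z|$, and set $r=0$ if $z\in W$. There are three ranges.

If $s\ge r/4$, apply Lemma \ref{l:graph} at the smallest scale $r_l\ge4s$ with $l\le l(z)$. It gives $\dist(z'-z,T_{q_0}W)\le Cs^{5/4}$. For $z\in W$ this proves the claim with $V_z=T_zW$.

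If $D/20\le s\le r/4$, then \eqref{e:loglip} at scale $r$, together with \eqref{e:stop}, gives
\[
\dist(z'-z,T_{q_0}W)\le C\eps\log(1/\eps)\,s\le Cs^{7/6}.
\]

It remains to consider $s\le D/20$. By (K4), the set $(Z-z)/D$ is, in $\bB_{1/10}$, the graph over $T_{q_0}W$ of a map $\hat\gamma$ with bounded $C^{1,\theta}$ norm. By \eqref{e:loglip} and \eqref{e:stop}, $|\hat\gamma|\le CD^{1/6}$. Interpolation gives
\[
\|\hat\gamma\|_{C^{1,\alpha}}\le C\,D^{\frac{\theta-\alpha}{6(1+\theta)}}\le CD^\alpha .
\]
Let $V_z$ be the tangent plane to this graph at $z$. Scaling back proves \eqref{e:holder} in the last range. In the first two ranges, replacing $T_{q_0}W$ by $V_z$ costs at most $CD^\alpha s\le Cs^{1+\alpha}$. The claim follows.

By \eqref{e:holder} and Lemma \ref{l:holes}, near $0$ the set $Z$ is the graph $\Gamma$ of a $C^{1,\alpha}$ map $\gamma:V\to\R^2$. It is tangent to $W$ along $\Gamma\cap W$, and it equals $W$ if $\bC_0$ is not critical.

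By Lemma \ref{l:ordinary}, the flat cycle $\partial T+k\cur W$ is supported in $\Gamma$. It is therefore a constant multiple of $\cur\Gamma$. Counting the $N$ sheets shows that the multiple is $N+k=p$. With Lemma \ref{l:ordinary}, (K4) and Step one, this proves that $0$ is a junction point.

\medskip\emph{Step three: wedges.}
For a special direction $\nu$, let $\mathcal K_\nu$ be the set of points $(x,y)$ such that $x-\gamma(y)$ is nonzero and makes an angle less than $\vartheta$ with $\nu$. We claim that near $0$ the set $\spt T\setminus\Gamma$ is contained in the union of these disjoint wedges.

Let $q_i=(x_i,y_i)\to0$ be points of $\spt T\setminus\Gamma$. Put
\[
z_i=(\gamma(y_i),y_i),\qquad s_i=|q_i-z_i|,\qquad D_i=\dist(z_i,W).
\]
We may assume that $D_i/s_i$ has a limit in $[0,\infty]$.

Suppose that the limit is $0$. Take the largest $l\le l(z_i)$ with $r_l>2s_i$. Either $r_l\le Cs_i$, or $l=l(z_i)$ and $\eps_lr_l\le D_i/c_*$. In both cases $\eps_lr_l=o(s_i)$. By (F2), $q_i-z_i$ lies within $o(s_i)$ of a book that is $C\eps_*$-close to $\bC_0$. So $q_i\in\mathcal K_{\nu_j}$ for some $j$.

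If the limit is positive and finite, the claim follows from Lemma \ref{l:micro}, applied at scale $r_{l(z_i)}$. If it is infinite, the claim follows from (K4).

\medskip\emph{Step four: the sheets.}
Let $\nu$ be the direction of a page of $\bC_0$ of multiplicity $\kappa_\nu$, with $\nu\ne e$ in the critical case. The restriction $T_\nu$ of $T$ to $\mathcal K_\nu$ is an area minimizing integral current with boundary supported in $\Gamma$. Counting sheets gives $\partial T_\nu=\kappa_\nu\cur\Gamma$. Its density at $0$ is $\kappa_\nu/2$.

By (K5), $T_\nu$ is a sum of $\kappa_\nu$ minimizers with boundary $\Gamma$. Each of them has density at least $1/2$ at $0$, hence exactly $1/2$. So each is a $C^{1,\alpha}$ hypersurface with boundary near $0$. This proves (a). It also proves the decomposition in (b), where $S$ is the restriction of $T$ to $\mathcal K_e$.

Finally, let $\kappa=0$. By (K5), $S$ is a sum of $k$ minimizers with boundary $\cur\Gamma-\cur W$. By the first case of Step three, every $(x,y)\in\spt S$ near $0$ satisfies
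\[
|x-\gamma(y)|\le C\dist\big((\gamma(y),y),W\big).
\]
Around a point $z\in\Gamma\setminus W$ near $0$, at scale $D$, Lemma \ref{l:micro} shows that $S$ is close to $k$ copies of a flat strip. Hence each of the $k$ summands is close to a single copy. By the interior and boundary regularity theorems for multiplicity one \cite{All,DS}, each summand is there a graph of small slope, with one edge on $\Gamma$ and the other on $W$. These pieces exhaust $\spt S\setminus(\Gamma\cap W)$, which completes the proof of (b). \qed

\subsection{Proof of Theorem \ref{t:odd} and Corollary \ref{c:dense}}
Let $\mathcal S$ be the set of points of $W\cap Z$ at which no tangent cone is an admissible book. By Lemma \ref{l:ordinary} and Theorem \ref{t:any}, every other point of $W$ is ordinary or a junction point. By Step one above, $W\setminus\mathcal S$ is relatively open.

Points of $W\cap Z$ have density at least $N/2$. Since $p$ is odd, Proposition \ref{p:cones} shows that no tangent cone at a point of $\mathcal S$ is invariant along $V$. Hence $\dim\mathcal S\le m-2$.

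Let $m=2$, and suppose that distinct points $q_i\in\mathcal S$ converge to $q$. Rescale around $q$ by $|q_i-q|$. Along a subsequence we obtain a cone $\bC$, and the rescaled points converge to some $v\in V\setminus\{0\}$. By semicontinuity $\Theta_\bC(v)\ge N/2$. A tangent cone $\bC_0$ to $\bC$ at $v$ is invariant along $V$, so it is an admissible book. For large $i$ the current $T$ is then $(\bC_0,\eps_*)$-close around $q_i$ at a suitable scale. Step one with $z=q_i$ gives $q_i\notin\mathcal S$, a contradiction. So $\mathcal S$ is discrete.

For Corollary \ref{c:dense}, remove from $W$ the set $\mathcal S$ and the relative boundary of $W\cap Z$. Both sets are closed and nowhere dense. Near each remaining point, $T$ is an integral minimizer with boundary $-k\cur W$ or $N\cur W$, and (K5) applies. \qed

\subsection{Proof of Proposition \ref{p:example}}
Since $N>k$, there is a critical book $\bC$. The cycle $\bC^+$ is minimizing by the paired calibration argument of Lawlor and Morgan \cite{LM}. Indeed, order its $p$ pages cyclically and set $\xi_a=\sum_{j\le a}n_j$ for $a\in\mathbb Z/p\mathbb Z$. Then $|\xi_a-\xi_b|$ is at most the distance between $a$ and $b$ in $\mathbb Z/p\mathbb Z$, with equality across every page.

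Choose a smooth function $f\ge0$ on $V$ with zero set $K$. Let $W=\{(f(y)e,y):y\in V\}$ and
\[
T=\bC+k\cur{\{(te,y):0<t<f(y)\}} .
\]
Then $T$ is a part of $\bC^+$ with additive masses, so it is minimizing. Moreover $\partial T=p\cur V-k\cur W$ and $V\cap W=K$. \qed

\appendix
\section{Proof of \eqref{e:mono}}\label{a:mono}

Testing \eqref{e:fv} with radial vector fields centered at $z$ gives
\[
\mathcal I(z,r)+\mathcal D(z,r)+\omega_m\Theta(z)=\frac{\|T\|(\bB_r(z))}{r^m}+kJ,\qquad
J:=\int_0^r\frac{d\rho}{\rho^{m+1}}\int_{W\cap\bB_\rho(z)}|w| .
\]
Take coordinates centered at the point of $W$ nearest to $z$. Then $z=(x_z,0)$ with $|x_z|=D$, and $W$ is the graph of a map $b$ with $|b|\le C\beta|y|^2$ and $|Db|\le C\beta|y|$.

On $W\cap\bB_\rho(z)$ we have $|w|\le D+C\beta\rho^2$ and $(1-C\beta D)|y|^2\le\rho^2-D^2$. The inner integral in $J$ therefore vanishes for $\rho\le D$. For $\rho>D$ it is at most
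\[
(D+C\beta\rho^2)(1+C\beta\rho)\,\omega_{m-1}(\rho^2-D^2)^{(m-1)/2}.
\]
If $D=0$ this gives $J\le C\beta r$, and \eqref{e:mono} follows by adding $k\omega_m/2$ to both sides. If $D>0$, the substitution $s=D/\rho$ gives
\[
J\le\omega_{m-1}\int_{D/r}^1(1-s^2)^{(m-1)/2}\,ds+C\beta r\le\frac{\omega_m}2-\omega_{m-1}\frac Dr+C\frac{D^3}{r^3}+C\beta r ,
\]
which again yields \eqref{e:mono}. \qed

\end{document}
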